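# When Does the Nonlinear Filter Inherit a Spectral Gap?

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Markov process with a spectral gap forgets its initial law at an exponential rate that does not involve the dimension. It has been an open problem whether any functional inequality for the signal gives the nonlinear filter the same property. For signals that do not converge in total variation, the general theory provides no rate.

This paper shows that a logarithmic Sobolev inequality suffices. If its constant is $\lambda$ and the observation function is bounded by $\sigma$, the variance of the dual process decays at rate at least $(\lambda/3400)\exp(-160\sigma^2/\lambda)$, on any Polish state-space. The proof bounds from below the Lagrangian of the dual optimal control problem of Kim, Mehta and Meyn. The exponential dependence on $\sigma^2/\lambda$ is shown to be unavoidable, and a spectral gap alone is shown to be insufficient.

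## I. Introduction

In 1971, Kunita asserted that the filter of an ergodic Markov signal is itself ergodic [2]. His argument exchanges an intersection and a supremum of $\sigma$-fields, a step later found to be unjustified [3]. Van Handel proved the assertion for absolutely regular signals, whose transition laws converge in total variation [4], and showed that it is false in general [5]. Absolute regularity typically fails in infinite dimension. There, and in large finite dimension, the usual source of convergence rates is a functional inequality. Two questions arise: (i) Which functional inequality for the signal makes the filter forget its prior exponentially fast, at a dimension-free rate? (ii) What is the best such rate?

Most known rates for the filter are of two types. The first rests on a global or local minorization of the transition kernel [7], [8], which is unavailable when the transition laws are mutually singular. The second requires linear or log-concave structure in the model [9], [10], [11].

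The main general theory in infinite dimension is due to Tong and van Handel [6]. Its conclusions are qualitative. Its authors single out quantitative stability as an open direction, and consider it unlikely that functional inequalities are preserved by conditioning.

*The contribution of this paper is the sharp order of the forgetting time for log-Sobolev signals.* Over all reversible signals with log-Sobolev constant $\lambda$, and all measurable observation functions bounded by $\sigma$, the worst forgetting time is
$$\lambda^{-1}\exp\big(\Theta(\sigma^2/\lambda)\big)\qquad\text{as }\sigma^2/\lambda\to\infty .$$
The upper bound extends to non-reversible hypercontractive signals and to observation functions with an exponential moment. It also justifies Kunita's exchange for this class, which contains signals that are not absolutely regular.

The method starts from the duality of Kim, Mehta and Meyn [1], a paper that does not consider stability. The closest earlier work is that of Kim and Mehta [12] and, for finite models in discrete time, Mehta [13]. They reduce stability to variance decay for the dual process, and bound the decay by a product of Poincaré constants of the posterior. That reduction is theirs. The new step is to control these random constants by the signal's own functional inequality, uniformly in the state-space. Combining hypercontractivity with Hölder's inequality to absorb a Feynman–Kac weight is a classical device [14]. It is used in [15] for propagators whose reference measures are assumed to satisfy log-Sobolev inequalities. No inequality for the posterior is assumed here.

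Sec. II introduces the model and the dual process. The rate is obtained in Sec. III, and its optimality in Sec. IV. Weaker functional inequalities are considered in Sec. V. All proofs are in the Appendix.

## II. Problem Formulation

**Notation:** The state-space $\mathbb S$ is Polish. For a function $f$ and $p\ne0$, $\|f\|_p:=\mu(|f|^p)^{1/p}$, where $\mu$ is the invariant law introduced below. The same symbol is used for norms of random variables. Relative entropy is denoted by $\mathsf H(\nu|\mu)$, and $\|\nu-\nu'\|_{\rm TV}$ is the total mass of $|\nu-\nu'|$.

### A. Filtering problem

The signal $X$ is a stationary Markov process with càdlàg paths, invariant law $\mu$ and semigroup $P_t$. The observation is
$$Z_t=\int_0^t h(X_s)\,ds+W_t ,$$
where $h:\mathbb S\to\mathbb R^m$ is measurable and $W$ is a standard Wiener process independent of $X$. Set $\mathcal Z_t:=\sigma(Z_s:s\le t)$ and $\mathcal F_t:=\sigma(X_s,Z_s:s\le t)$. The filter $\pi_t$ is the conditional law of $X_t$ given $\mathcal Z_t$.

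For a prior $\nu\ll\mu$, the measure $\mathsf P^\nu$ has density $\frac{d\nu}{d\mu}(X_0)$ with respect to $\mathsf P$, and $\pi^\nu_t$ is its filter. Expectation given $X_0=x$ is written $\mathsf E^x$. The filter that knows the initial state is
$$\pi_t^{X_0}(f):=\mathsf E[f(X_t)\mid X_0,\mathcal Z_t].$$

### B. Hypercontractive signals

**Assumption A1:** There is a $\tau>0$ such that, for all measurable $f,g\ge0$,
$$\|f\|_{10/11}\,\|g\|_{10/11}\;\le\;\mathsf E[f(X_0)g(X_\tau)]\;\le\;\|f\|_{12/11}\,\|g\|_{12/11}. \tag{1}$$

**Assumption A2:** $\ \Lambda:=\mathsf E\exp\big(66\int_0^\tau|h(X_t)|^2dt\big)<\infty$.

Throughout, $K:=\frac1{11}\log\Lambda$. Both assumptions are invariant under time reversal. The numerical constants in this paper are not optimized.

A reversible signal with Dirichlet form $\mathcal E$ satisfies the log-Sobolev inequality with constant $\lambda>0$ if
$$\operatorname{Ent}_\mu(f^2)\le\frac2\lambda\,\mathcal E(f,f)\quad\text{for all $f$ in the domain of }\mathcal E. \tag{2}$$
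The following is a form of the forward and reverse hypercontractivity theorems [16], [17].

**Proposition 1.** *If $X$ is reversible and (2) holds, then A1 holds with $\tau=\lambda^{-1}\log11$, and $\Lambda\le\mu\big(\exp(160|h|^2/\lambda)\big)$.*

**Remark 1.** Inequality (2) holds for Langevin diffusions whose potential is smooth and strongly convex outside a compact set [18]. It also holds for the high-temperature stochastic Ising model on $\mathbb Z^d$ [19]. The simplest infinite-dimensional example is a sequence of independent spins, each flipping at rate $\lambda/2$. In that example $P_t(x,\cdot)$ and $\mu$ are mutually singular for all $t$ and $x$, by the law of large numbers.

### C. Dual optimal control problem

Let $F$ be a $\mathcal Z_T$-measurable random function with $\mathsf E[F(X_T)^2]<\infty$, and set $F^\circ:=F-\pi_T(F)$. For finite-state signals and diffusions with generator $\mathcal A$, the problem of estimating $F^\circ(X_T)$ is dual to the following problem [1]:
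$$\begin{aligned}
&\text{Min}_U\quad \mathsf J(U)=\tfrac12\operatorname{Var}_\mu(Y_0)+\mathsf E\int_0^T\mathcal L(Y_t,V_t,U_t;\pi_t)\,dt\\
&\text{Subj.}\quad dY_t=-\big(\mathcal AY_t+h^\top(U_t+V_t)\big)dt+V_t^\top dZ_t,\qquad Y_T=F^\circ .
\end{aligned}$$
Here $\mathcal L$ is the Lagrangian of [1], and $2\mathsf J(U)$ is the mean-square error of the estimator $\mu(Y_0)-\int_0^TU_t^\top dZ_t$.

Because $F^\circ$ is centered, $U=0$ is optimal. Along the optimal trajectory, $Y_t(X_t)$ is a martingale, and its mean-square increment over an interval is twice the expected integral of $\mathcal L$. This description is meaningful for every signal, so it is taken as the definition. The *dual process* is the $\mathcal Z_t$-measurable random function $Y_t$ given by
$$Y_t(X_t)=\mathsf E[F^\circ(X_T)\mid\mathcal F_t].$$
It exists by the Markov property. If $F$ is bounded, a bounded version is used.

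For $s\le t\le T$, the tower property and the orthogonality of martingale increments give $\pi_t(Y_t)=0$ and
$$\mathsf E[\pi_t(Y_t^2)\mid\mathcal Z_s]=\pi_s(Y_s^2)+\mathsf E\big[|Y_t(X_t)-Y_s(X_s)|^2\,\big|\,\mathcal Z_s\big]. \tag{3}$$
The last term is, up to the factor two, the cost incurred on $[s,t]$. No well-posedness theory for the backward equation is needed below.

### D. Duality relationship

Define the contraction coefficient
$$\kappa(T):=\sup\{\mu(Y_0^2):\mathsf E[F(X_T)^2]\le1\}\le1 .$$
When $h=0$, it equals the squared norm of $P_T$ on mean-zero functions in $L^2(\mu)$. Exponential decay of $\kappa$ is therefore the conditional counterpart of a spectral gap.

For $f\in L^1(\mu)$, set
$$R_Tf:=\mathsf E[f(X_0)\mid X_T,\mathcal Z_T]-\mathsf E[f(X_0)\mid\mathcal Z_T].$$
The next statement is a variant of the reduction in [12].

**Proposition 2.** *For $f\in L^2(\mu)$, the function $T\mapsto\|R_Tf\|_2$ is non-increasing, and*
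$$\|R_Tf\|_2^2\le\kappa(T)\operatorname{Var}_\mu(f).$$
*If $f\in L^1(\mu)$ is the density of a probability measure $\nu$, then*
$$\mathsf E^\nu\|\pi_T^\nu-\pi_T\|_{\rm TV}=\|R_Tf\|_1,\qquad \mathsf E^\nu\mathsf H(\pi^\nu_T|\pi_T)\le\|R_Tf\|_2 .$$

## III. Solution for the Hypercontractive Case

### A. Coercivity of the Lagrangian

For a probability density $\rho$ with respect to $\mu$, define
$$\Phi(\rho):=\|\rho\|_6\,\|1/\rho\|_5 .$$
Each factor is at least one. The first result bounds the cost over one block of length $\tau$ from below by the variance at the start of the block.

**Proposition 3.** *Assume A1 and A2. Let $\pi=\rho\mu$ with $\Phi(\rho)<\infty$. Let $F$ be a bounded $\mathcal Z_\tau$-measurable random function, and set $y(x):=\mathsf E^x[F(X_\tau)]$. Then*
$$\operatorname{Var}_\pi(y)\le9e^{3K}\,\Phi(\rho)\;\mathsf E^\pi|F(X_\tau)-y(X_0)|^2 .$$

The second result shows that the factor $\Phi$ stays under control along the filter.

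**Proposition 4.** *Assume A1 and A2. The densities $\rho_n:=d\pi_{n\tau}/d\mu$ exist, $\Phi(\rho_n)<\infty$ a.s., and for every $N\ge1$,*
$$\mathsf P\Big(\sum_{n=0}^{N-1}\log\Phi(\rho_n)>(6K+2)N\Big)\le e^{-N}.$$

### B. Variance decay

**Theorem 1.** *Assume A1 and A2. Then for all $T\ge0$,*
$$\kappa(T)\le3e^{-\gamma T},\qquad\gamma:=\frac1{1400\,\tau\Lambda}.$$
*In particular, for a reversible signal satisfying (2),*
$$\gamma\ge\frac{\lambda}{3400\;\mu\big(\exp(160|h|^2/\lambda)\big)} .$$

The bound involves neither the state-space nor the dimension $m$. No continuity, locality or smallness is required of a bounded $h$.

### C. Stability of the nonlinear filter

**Theorem 2.** *Assume A1 and A2.*

*(i) For every $\nu\ll\mu$, $\ \mathsf E^\nu\|\pi^\nu_T-\pi_T\|_{\rm TV}\to0$. Both this quantity and $\mathsf E^\nu\mathsf H(\pi_T^\nu|\pi_T)$ are at most $\sqrt{3\chi^2(\nu|\mu)}\;e^{-\gamma T/2}$.*

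*(ii) For every $f\in L^2(\mu)$,*
$$\mathsf E|\pi_T^{X_0}(f)-\pi_T(f)|^2\le3e^{-\gamma T}\operatorname{Var}_\mu(f).$$

*(iii) Extend the model to negative times by stationarity, and let $\mathcal Z^-$ be generated by the observation increments before time $0$. Then, up to null sets,*
$$\bigcap_{T>0}\big(\mathcal Z^-\vee\sigma(X_s:s\le-T)\big)=\mathcal Z^- .$$

**Remark 2.** Part (iii) is Kunita's exchange. Part (i) also compares two non-stationary priors. If $\nu\le M\nu'$, then
$$\mathsf E^\nu\|\pi^\nu_T-\pi_T^{\nu'}\|_{\rm TV}\le\mathsf E^\nu\|\pi^\nu_T-\pi_T\|_{\rm TV}+M\,\mathsf E^{\nu'}\|\pi^{\nu'}_T-\pi_T\|_{\rm TV}.$$

## IV. Optimality of the Rate

Define the forgetting time $T_*:=\inf\{T:\kappa(T)\le1/5\}$.

**Theorem 3.** *There are absolute constants $c,s_0>0$ with the following property. Whenever $\sigma^2\ge s_0\lambda>0$, there exist a finite-state reversible signal satisfying (2), an observation function with $|h|\le\sigma$, and a prior with $\chi^2(\nu|\mu)=1$, such that*
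$$\mathsf E^\nu\|\pi_T^\nu-\pi_T\|_{\rm TV}\ge\tfrac12\qquad\text{for all }T\le\lambda^{-1}e^{c\sigma^2/\lambda}.$$
*Consequently, over all reversible models satisfying (2) and $|h|\le\sigma$,*
$$\lambda^{-1}e^{c\sigma^2/\lambda}\;\le\;\sup T_*\;\le\;10^4\,\lambda^{-1}e^{160\sigma^2/\lambda}.$$

The example consists of independent spins, observed through a function that is invariant under a global flip. Rebeschini and van Handel used this symmetry to produce a phase transition in infinite volume [20]. Here the volume is finite and proportional to $\sigma^2/\lambda$, and $m$ is its square.

## V. Weaker Functional Inequalities

Stability survives when (2) is weakened to entropy decay and A2 is weakened to finite energy. An exponential rate is not proved under these hypotheses.

**Proposition 5.** *Suppose $\mu(|h|^2)<\infty$. Suppose also that, for some $\lambda>0$,*
$$\mathsf H(\nu P_t|\mu)\le e^{-\lambda t}\mathsf H(\nu|\mu)\quad\text{for all }\nu\ll\mu,\ t\ge0 .$$
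*Then $\mathsf E^\nu\|\pi^\nu_T-\pi_T\|_{\rm TV}\to0$ for every $\nu\ll\mu$.*

Entropy cannot be replaced by variance.

**Proposition 6.** *There exist a reversible Feller signal on a compact space with a spectral gap, a bounded continuous $h$, and a prior $\nu\le2\mu$, such that $\inf_T\mathsf E^\nu\|\pi^\nu_T-\pi_T\|_{\rm TV}>0$.*

The example is a random walk in random scenery, as in [5]. The walk is placed on a free group to obtain the gap, and an entropy count replaces the scenery reconstruction theorem used there.

## Appendix

### A. Proof of Prop. 1

The computation is that of [16], [17], recalled here for a general state-space. Let $g$ be bounded above and below by positive constants. Set $u=P_tg$ and $q=1+(p-1)e^{2\lambda t}$, with $p\neq1$. For $t>0$ and $q\ne0$,
$$\frac d{dt}\log\|u\|_q=\frac{q-1}{\mu(u^q)}\Big(\frac{2\lambda}{q^2}\operatorname{Ent}_\mu(u^q)-\frac{\mathcal E(u^{q-1},u)}{q-1}\Big).$$
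For $a,b>0$, the Cauchy–Schwarz inequality applied to $\int_b^as^{q/2-1}ds$ gives
$$\frac{(a^{q-1}-b^{q-1})(a-b)}{q-1}\ge\frac4{q^2}(a^{q/2}-b^{q/2})^2 .$$
By reversibility, it follows that $\mathcal E(u^{q-1},u)/(q-1)\ge4q^{-2}\mathcal E(u^{q/2},u^{q/2})$. By (2), the bracket above is non-positive.

Thus $\|u\|_q$ decreases when $p>1$ and increases when $p<1$. It is continuous across $q=0$. Since $e^{2\lambda\tau}=121$,
$$\|P_\tau g\|_{12}\le\|g\|_{12/11},\qquad\|P_\tau g\|_{-10}\ge\|g\|_{10/11}.$$
Hölder's inequality and its reverse now give (1). General $g\ge0$ follows by truncation. The bound on $\Lambda$ follows from Jensen's inequality in time and $66\log11<160$. ∎

### B. Proof of Prop. 2

By the Markov property,
$$\mathsf E[f(X_0)\mid X_T,\mathcal Z_T]=\mathsf E[f(X_0)\mid\mathcal Z_\infty\vee\sigma(X_s:s\ge T)],$$
so this process is a reverse martingale in $T$. The process $\mathsf E[f(X_0)\mid\mathcal Z_T]$ is a martingale. Since $\|R_Tf\|_2^2$ is the difference of their second moments, it is non-increasing.

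For every $F$,
$$\mathsf E[R_Tf\cdot F(X_T)]=\mathsf E[f(X_0)F^\circ(X_T)]=\mu(fY_0). \tag{4}$$
Since $\mu(Y_0)=0$, taking the supremum over $F$ gives the $L^2$ bound.

Now let $f=d\nu/d\mu$, and set $L:=\mathsf E[f(X_0)\mid\mathcal Z_T]$, the density of $\mathsf P^\nu$ on $\mathcal Z_T$. By Bayes' formula,
$$\frac{d\pi^\nu_T}{d\pi_T}(X_T)=1+\frac{R_Tf}{L}\quad\text{on }\{L>0\},$$
and $R_Tf=0$ on $\{L=0\}$. This gives the total variation identity. For the entropy bound, use $\mathsf H\le\log(1+\chi^2)\le\sqrt{\chi^2}$ together with
$$\mathsf E\big[L^2\chi^2(\pi^\nu_T|\pi_T)\big]=\|R_Tf\|_2^2 .\qquad∎$$

### C. Preliminary estimates

Let $\tilde{\mathsf P}$ be the measure under which $X$ is stationary and $Z$ is an independent Wiener process. Norms under $\tilde{\mathsf P}$ are written $\|\cdot\|_{p,\sim}$. On $[0,\tau]$, the density of $\mathsf P$ with respect to $\tilde{\mathsf P}$ is
$$G:=\exp\Big(\int_0^\tau h(X_t)^\top dZ_t-\tfrac12Q\Big),\qquad Q:=\int_0^\tau|h(X_t)|^2dt .$$
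Fix a jointly measurable version. Write $G_z$ for the function of the signal path obtained by freezing the observation path at $z$. Since $\tilde{\mathsf E}[G^a\mid X]=e^{a(a-1)Q/2}$, Assumption A2 gives
$$\|G\|_{11,\sim}\le e^K,\qquad\|1/G\|_{11,\sim}\le e^K. \tag{5}$$

**Lemma 1.** *Assume A1. Let $w>0$ be a function of the signal path on $[0,\tau]$ with $w,1/w\in L^{11}$, and let $0\le f\in L^{6/5}(\mu)$. Let $u(x)$ be either $\mathsf E[wf(X_0)\mid X_\tau=x]$ or $\mathsf E[wf(X_\tau)\mid X_0=x]$. Then*
$$\|u\|_6\le\|w\|_{11}\|f\|_{6/5},\qquad\text{and, if }f\neq0,\quad\|1/u\|_5\le\frac{\|1/w\|_{11}}{\|f\|_{5/6}} .$$

*Proof.* By the symmetry of (1), it suffices to treat the first $u$. For $g\ge0$, put $\xi=f(X_0)g(X_\tau)$, so that $\mu(ug)=\mathsf E[w\xi]$. Hölder's inequality gives
$$\frac{\|\xi\|_{11/12}}{\|1/w\|_{11}}\le\mathsf E[w\xi]\le\|w\|_{11}\|\xi\|_{11/10}.$$
Apply the upper half of (1) to $f^{11/10},g^{11/10}$, and the lower half to $f^{11/12},g^{11/12}$:
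$$\frac{\|f\|_{5/6}\|g\|_{5/6}}{\|1/w\|_{11}}\le\mu(ug)\le\|w\|_{11}\|f\|_{6/5}\|g\|_{6/5}.$$
The right inequality gives the first claim by duality.

In the left inequality, take $g=(u+\eta)^{-6}$ with $\eta>0$, and set $J=\mu((u+\eta)^{-5})$. Then $\mu(ug)\le J$ and $\|g\|_{5/6}=J^{6/5}$. Hence $J^{1/5}\le\|1/w\|_{11}/\|f\|_{5/6}$. Let $\eta\downarrow0$. ∎

**Lemma 2.** *Assume A1 and A2.*

*(a) If $\mu(f)=0$, then $\|P_\tau^*f\|_{4/3}\le\frac12\|f\|_{4/3}$, where $P_\tau^*$ is the adjoint of $P_\tau$.*

*(b) If $F$ and $y$ are as in Prop. 3, then $\|y\|_6\le e^K\|F(X_\tau)\|_{4/3,\sim}$.*

*Proof.* (a) Apply the upper half of (1) to $1+s\varphi$ and $1+s\psi$, where $\varphi,\psi$ are bounded with mean zero. Comparing the terms of order $s^2$ gives
$$\mathsf E[\varphi(X_0)\psi(X_\tau)]\le\tfrac1{22}\big(\|\varphi\|_2^2+\|\psi\|_2^2\big).$$
So the operator $f\mapsto P^*_\tau f-\mu(f)$ has norm at most $1/11$ on $L^2$. Its norm on $L^1$ is at most $2$. By the Riesz–Thorin theorem, its norm on $L^{4/3}$ is at most $\sqrt{2/11}<\frac12$.

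(b) Write $F_z$ for $F$ on the observation path $z$. Then $y(x)$ is the Wiener average over $z$ of $\mathsf E[G_zF_z(X_\tau)\mid X_0=x]$. By Minkowski's inequality and Lemma 1,
$$\|y\|_6\le\tilde{\mathsf E}\big[\|G_Z\|_{11}\|F_Z\|_{6/5}\big]\le\big(\tilde{\mathsf E}\|G_Z\|_{11}^4\big)^{1/4}\big(\tilde{\mathsf E}\|F_Z\|_{4/3}^{4/3}\big)^{3/4}.$$
The first factor is at most $e^K$, by Jensen's inequality and (5). ∎

### D. Proof of Prop. 3

Set $\Delta:=F(X_\tau)-y(X_0)$, $\ d:=\|\Delta\|_{4/3,\sim}$, and $a:=\mu(y)$.

**Step 1:** The cost controls $d$. The density of $\mathsf P^\pi$ with respect to $\tilde{\mathsf P}$ is $w=\rho(X_0)G$. Hölder's inequality gives
$$\tilde{\mathsf E}|\Delta|^{4/3}\le(\tilde{\mathsf E}[w\Delta^2])^{2/3}(\tilde{\mathsf E}[w^{-2}])^{1/3}.$$
Moreover, $\|1/w\|_{2,\sim}\le\|1/\rho\|_5\|1/G\|_{10/3,\sim}$. By (5),
$$d^2\le e^K\|1/\rho\|_5\;\mathsf E^\pi[\Delta^2]. \tag{6}$$

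**Step 2:** $F$ is close to a constant. Under $\tilde{\mathsf P}$, the observation is independent of the signal, so
$$\tilde{\mathsf E}[\Delta\mid X_\tau,\mathcal Z_\tau]=F(X_\tau)-P^*_\tau y(X_\tau).$$
The right-hand side therefore has $L^{4/3}(\tilde{\mathsf P})$ norm at most $d$. By the triangle inequality and Lemma 2(a),
$$\|y-a\|_{4/3}\le2d+\|P_\tau^*(y-a)\|_{4/3}\le2d+\tfrac12\|y-a\|_{4/3}.$$
Since $y$ is bounded, $\|y-a\|_{4/3}\le4d$. Hence
$$\|F(X_\tau)-a\|_{4/3,\sim}\le d+\|P_\tau^*(y-a)\|_{4/3}\le3d .$$

**Step 3:** Lemma 2(b), applied to $F-a$, gives $\|y-a\|_6\le3e^Kd$. Therefore
$$\operatorname{Var}_\pi(y)\le\mu\big(\rho(y-a)^2\big)\le\|\rho\|_{3/2}\|y-a\|_6^2\le9e^{2K}\|\rho\|_6\,d^2 .$$
Combining this with (6) proves the claim. ∎

### E. Proof of Prop. 4

**Step 1:** A pathwise recursion. Let $z_n:=(Z_{n\tau+s}-Z_{n\tau})_{0\le s\le\tau}$, and define
$$\Gamma(z):=\|G_z\|_{11}\|1/G_z\|_{11}\ge1 .$$
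This is finite for Wiener-almost every $z$.

Start from $\rho_0=1$. By Bayes' formula, $\rho_{n+1}(x)$ is proportional to $\mathsf E[G_z\,\rho(X_0)\mid X_\tau=x]$, evaluated at $z=z_n$ and $\rho=\rho_n$. The functional $\Phi$ is unchanged when its argument is multiplied by a constant. Lemma 1 thus gives
$$\Phi(\rho_{n+1})\le\Gamma(z_n)\,\frac{\|\rho_n\|_{6/5}}{\|\rho_n\|_{5/6}} .$$
Since $\|\rho_n\|_1=1$, interpolation of norms gives
$$\|\rho_n\|_{6/5}\le\|\rho_n\|_6^{1/5},\qquad 1\le\|\rho_n\|_{5/6}^{25/31}\|\rho_n\|_6^{6/31}.$$
The ratio above is therefore at most $\|\rho_n\|_6^{1/5+6/25}\le\Phi(\rho_n)^{1/2}$. Hence
$$\log\Phi(\rho_{n+1})\le\tfrac12\log\Phi(\rho_n)+\log\Gamma(z_n).$$
Summing, with $\Phi(\rho_0)=1$,
$$\sum_{n<N}\log\Phi(\rho_n)\le2\sum_{n<N}\log\Gamma(z_n). \tag{7}$$

**Step 2:** An exponential moment. Under $\tilde{\mathsf P}$, the $z_n$ are i.i.d. By the Cauchy–Schwarz and Jensen inequalities and (5), $\tilde{\mathsf E}[\Gamma(z_0)^2]\le e^{4K}$.

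Let $G^{(N)}$ be the density of $\mathsf P$ with respect to $\tilde{\mathsf P}$ on $[0,N\tau]$. By Lemma 1, the operator $f\mapsto\mathsf E[e^Qf(X_\tau)\mid X_0=\cdot\,]$ has norm at most $\|e^Q\|_{11}\le e^{K/6}$ on $L^2(\mu)$. The Markov property then gives
$$\tilde{\mathsf E}\big[(G^{(N)})^2\big]=\mathsf E\exp\int_0^{N\tau}|h(X_t)|^2dt\le e^{KN/6}.$$
By the Cauchy–Schwarz inequality,
$$\mathsf E\prod_{n<N}\Gamma(z_n)=\tilde{\mathsf E}\Big[G^{(N)}\prod_{n<N}\Gamma(z_n)\Big]\le e^{KN/12}e^{2KN}\le e^{3KN}.$$
Markov's inequality shows that $\sum_{n<N}\log\Gamma(z_n)$ exceeds $(3K+1)N$ with probability at most $e^{-N}$. The claim follows from (7). ∎

### F. Proof of Thm. 1

Assume first that $T\ge\tau$, and set $N:=\lfloor T/\tau\rfloor$.

**Step 1:** Bounded terminal conditions. Let $|F|\le1$, and define
$$v_n:=\pi_{n\tau}(Y_{n\tau}^2),\qquad c_n:=\frac1{9e^{3K}\Phi(\rho_n)}\le1,\qquad\Pi_n:=\prod_{j<n}\frac1{1+c_j}.$$
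Conditionally on $\mathcal Z_{n\tau}$, the signal and the observation increments on the next block have law $\mathsf P^{\pi_{n\tau}}$. Apply Prop. 3 with the past observations frozen and with terminal function $Y_{(n+1)\tau}$. The corresponding $y$ is $Y_{n\tau}$, which has mean zero under $\pi_{n\tau}$. By (3),
$$\mathsf E[v_{n+1}\mid\mathcal Z_{n\tau}]\ge(1+c_n)v_n .$$
Thus $\Pi_nv_n$ is a submartingale. Also $v_N\le\mathsf E[\operatorname{Var}_{\pi_T}(F)\mid\mathcal Z_{N\tau}]\le1$ and $\Pi_n\ge2^{-n}$. Hence
$$\mathsf E[v_n]\le2^n\,\mathsf E[\Pi_N],\qquad0\le n\le N. \tag{8}$$

For $b>0$, the function $s\mapsto\log(1+be^{-s})$ is convex and decreasing. Outside the event in Prop. 4, Jensen's inequality therefore gives $\Pi_N\le(1+e^{-9K-2}/9)^{-N}$. Using $\log(1+x)\ge x/2$ on $[0,1]$,
$$\mathsf E[\Pi_N]\le\delta^2:=2e^{-\beta N},\qquad\beta:=e^{-9K}/140. \tag{9}$$
The map $F\mapsto Y_0$ is linear, so for every bounded $F$,
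$$\|Y_0\|_2\le\delta\,\|F\|_\infty. \tag{10}$$

**Step 2:** Square-integrable terminal conditions. For any random variable $\xi$ on the first block, Hölder's inequality gives
$$\tilde{\mathsf E}|\xi|^{4/3}\le(\mathsf E|\xi|^{3/2})^{8/9}(\tilde{\mathsf E}[G^{-8}])^{1/9}.$$
By (5), $\|\xi\|_{4/3,\sim}\le e^K\|\xi\|_{3/2}$. Take $\xi=Y_\tau(X_\tau)$, which satisfies $\|\xi\|_{3/2}\le2\|F(X_T)\|_{3/2}$. Lemma 2(b) gives, for every bounded $F$,
$$\|Y_0\|_2\le2e^{2K}\|F(X_T)\|_{3/2}. \tag{11}$$

Now let $F$ be bounded with $\|F(X_T)\|_2\le1$. Split $F=F1_{|F|\le r}+F1_{|F|>r}$. The second part has $L^{3/2}$ norm at most $r^{-1/3}$. Apply (10) to the first part and (11) to the second, with $r=\delta^{-3/4}$:
$$\|Y_0\|_2\le\delta r+2e^{2K}r^{-1/3}\le3e^{2K}\delta^{1/4}.$$
Bounded $F$ are dense in $L^2$, and $N>T/\tau-1$. Hence
$$\kappa(T)\le Ae^{-\beta T/(4\tau)},\qquad A:=11e^{4K}.$$
This also holds for $T<\tau$, because $\kappa\le1$.

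**Step 3:** The prefactor. Since $\kappa\le1$, one has $\kappa\le\kappa^{1/\log A}$. Also $\log A\le2.4\,e^{2K}$. Therefore
$$\kappa(T)\le e\cdot\exp\Big(-\frac{e^{-11K}\,T}{1344\,\tau}\Big)\le3e^{-\gamma T}.$$
The last assertion of the theorem follows from Prop. 1 and $1400\log11<3400$. ∎

### G. Proof of Thm. 2

(i) The bounds follow from Prop. 2 and Thm. 1. The operators $R_T$ have norm at most $2$ on $L^1$, and $L^2(\mu)$ is dense in $L^1(\mu)$. This gives convergence for every $\nu\ll\mu$.

(ii) Consider the reversed signal $X_{T-t}$, in its right-continuous version, with observation $Z_T-Z_{T-t}$. This model satisfies A1 and A2 with the same $\tau$ and $\Lambda$. For it, $R_Tf$ equals $\pi^{X_0}_T(f)-\pi_T(f)$. Apply Prop. 2 and Thm. 1.

(iii) Let $\xi$ be bounded and $\mathcal F_{n\tau}$-measurable, and let $T\ge\max(n,1)\tau$. As in (4), and by (8)–(9),
$$\big\|\mathsf E[\xi\mid X_T,\mathcal Z_T]-\mathsf E[\xi\mid\mathcal Z_T]\big\|_1=\sup_{|F|\le1}\mathsf E[\xi\,Y_{n\tau}(X_{n\tau})]\le2^{n/2}\delta\,\|\xi\|_2 .$$
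The right-hand side tends to zero as $T\to\infty$.

By the Markov property, the first conditional expectation equals $\mathsf E[\xi\mid\mathcal G_T]$, where $\mathcal G_T:=\mathcal Z_\infty\vee\sigma(X_s:s\ge T)$. Martingale convergence gives
$$\mathsf E\Big[\xi\,\Big|\,\bigcap_T\mathcal G_T\Big]=\mathsf E[\xi\mid\mathcal Z_\infty].$$
Such $\xi$ are dense in $L^1(\mathcal F_\infty)$, so the two $\sigma$-fields agree up to null sets. Applying this to the time-reversed model gives the claim. ∎

### H. Proof of Thm. 3

Rescaling time reduces the statement to $\lambda=1$. Let $X$ consist of $n$ independent $\pm1$ spins, each flipping at rate $1/2$. Then (2) holds with $\lambda=1$ [16]. Take
$$h(x)=8000\,n^{-1/2}xx^\top\in\mathbb R^{n\times n},\qquad n=\lfloor\sigma^2/8000^2\rfloor,$$
so that $|h|\le\sigma$.

**Step 1:** Estimation up to sign. Divide time into slots $[t_k,t_{k+1}]$ with $t_k=k/200$. Call slot $k$ *good* if at most $n/100$ flips occur in it, and
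$$|u^\top(W_{t_{k+1}}-W_{t_k})u|\le n^{3/2}\quad\text{for all }u\in\{\pm1\}^n .$$
The number of flips is Poisson with mean $n/400$. Each quadratic form is centered Gaussian with variance $n^2/200$. For large $n$, a slot is therefore bad with probability at most
$$(e/4)^{n/100}+2^{n+1}e^{-100n}\le e^{-n/300}.$$

Let $u_k$ maximize $u^\top(Z_{t_{k+1}}-Z_{t_k})u$ over $\{\pm1\}^n$. On a good slot, $u^\top X_s$ varies by at most $0.02n$. Comparing the objective at $u_k$ and at $X_{t_k}$ gives
$$40\big(|u_k^\top X_{t_k}|/n+0.02\big)^2+1\ge40(0.98)^2-1 .$$
Hence $|u_k^\top X_{t_k}|\ge0.93n$. That is, one of $\pm u_k$ is within Hamming distance $0.035n$ of $X_{t_k}$.

**Step 2:** Tracking the sign. Let $N=\lceil200e^{n/400}\rceil$ and $\hat X_N:=X_{t_N}$. Going backward, let $\hat X_k$ be whichever of $\pm u_k$ is closer to $\hat X_{k+1}$.

Suppose all $N$ slots are good, and $\hat X_{k+1}$ is within $0.035n$ of $X_{t_{k+1}}$. The correctly signed $u_k$ is then within $0.08n<n/2$ of $\hat X_{k+1}$, so it is the one selected. By induction, $\hat X_0^\top X_0\ge0.93n$.

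For large $n$, $Ne^{-n/300}\le0.2$, and so $\mathsf E[\hat X_0^\top X_0]\ge n/2$. Some coordinate $i$ thus satisfies $\mathsf E[\hat X^i_0X^i_0]\ge1/2$.

**Step 3:** Let $f(x)=x^i$ and $\nu=(1+f)\mu$, so that $\chi^2(\nu|\mu)=1$. Since $h(-x)=h(x)$, one has $\mathsf E[f(X_0)\mid\mathcal Z_T]=0$. Hence $R_Tf$ is a reverse martingale. Since $\hat X_0$ is a function of $X_{t_N}$ and the observations up to $t_N$,
$$\|R_Tf\|_1\ge\|R_{t_N}f\|_1\ge\tfrac12\qquad\text{for }T\le e^{n/400}.$$
By Prop. 2, this is the first claim, and it implies $\kappa(T)\ge1/4$ for these $T$. The upper bound on $T_*$ follows from Thm. 1, since $3400\log15<10^4$. ∎

### I. Proof of Prop. 5

Duncan's theorem [21] is used here and in the next proof. If $Z=\int\theta\,dt+W$, with $\theta$ independent of $W$ and of finite mean energy, the mutual information is
$$I(\theta;Z_{[0,T]})=\tfrac12\int_0^T\mathsf E\big|\theta_t-\mathsf E[\theta_t\mid\mathcal Z_t]\big|^2dt. \tag{12}$$
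It is also applied conditionally on variables that are independent of the noise on the interval considered.

**Step 1:** Let $b:=\mu(|h|^2)$ and $I_t:=\mathsf E\,\mathsf H(\pi_t|\mu)=I(X_t;Z_{[0,t]})$. The chain rule, the hypothesis and (12) give
$$I_{t+s}\le e^{-\lambda s}I_t+bs/2 .$$
Iterating from $I_0=0$ and letting $s\downarrow0$ yields $I_t\le b/(2\lambda)$.

**Step 2:** Let $|F|\le1$, so that $|Y|\le2$. Fix $s>0$ and set $N=\lfloor T/s\rfloor$. By (3), there is a block $[t,t+s]$ on which $\Delta:=Y_{t+s}(X_{t+s})-Y_t(X_t)$ satisfies $\mathsf E[\Delta^2]\le1/N$.

Let $g$ be the average of $Y_{t+s}$ over the observation increments of this block, taken under Wiener measure. It is $\mathcal Z_t$-measurable and $|g|\le2$. Let $G$ and $Q$ now refer to this block. Since $\tilde{\mathsf E}[1/G\mid X]=e^Q$, the Cauchy–Schwarz inequality gives
$$|g(X_{t+s})-Y_t(X_t)|^2\le e^Q\,\mathsf E[\Delta^2\mid X,\mathcal Z_t].$$
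Splitting on the event $\{Q\le r\}$,
$$\mathsf E|g(X_{t+s})-Y_t(X_t)|\le e^{r/2}N^{-1/2}+4bs/r. \tag{13}$$

**Step 3:** The measure $\pi':=(1+Y_t/2)\pi_t$ is a probability measure with $\pi'\le2\pi_t$. Hence $\mathsf H(\pi'|\mu)\le2\mathsf H(\pi_t|\mu)+2$. By the hypothesis and Pinsker's inequality,
$$\mathsf E[Y_t(X_t)g(X_{t+s})\mid\mathcal Z_t]=2(\pi'P_s-\pi_tP_s)(g)\le16e^{-\lambda s/2}\sqrt{\mathsf H(\pi_t|\mu)+1}.$$
Together with (13) and Step 1,
$$\mu(Y_0^2)\le\mathsf E[Y_t(X_t)^2]\le16e^{-\lambda s/2}\sqrt{1+b/(2\lambda)}+2e^{r/2}N^{-1/2}+8bs/r .$$
Let $T\to\infty$, then $r\to\infty$, then $s\to\infty$. This shows that $\mu(Y_0^2)\to0$ uniformly over $|F|\le1$. By (4), $\|R_Tf\|_1\to0$ for $f\in L^2(\mu)$, and hence for $f\in L^1(\mu)$ by density. Prop. 2 completes the proof. ∎

### J. Proof of Prop. 6

Let $S$ be the rate-one simple random walk on the free group $\mathbb F_2$, started at the identity $o$. Let $\omega=(\omega(g))_{g\in\mathbb F_2}$ be i.i.d. uniform on $\{\pm1\}^m$, independent of $S$. Define
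$$X_t(g):=\omega(S_tg),\qquad h(x):=x(o).$$
This is a reversible Feller process on a compact space. Its invariant law is the product measure, and $X_0=\omega$.

**Step 1:** Spectral gap. The non-constant Walsh functions are indexed by the finite non-empty subsets of $\mathbb F_2\times\{1,\dots,m\}$. The group is torsion-free, so it acts freely on these subsets. The mean-zero subspace of $L^2(\mu)$ is thus a direct sum of copies of $\ell^2(\mathbb F_2)$.

The one-step transition operator of the walk has norm $\sqrt3/2$ on $\ell^2(\mathbb F_2)$ [22]. The gap is therefore $1-\sqrt3/2>1/8$, and $\mathsf P(S_t=o)\le e^{-t/8}$.

**Step 2:** Error without $X_0$. The local time $\ell_t:=\int_0^t1\{S_s=S_t\}\,ds$ has mean at most $8$, so $\mathsf P(\ell_t\le16)\ge1/2$. Given the path of $S$, the coordinates of $h(X_t)$ are independent signs, each observed in white noise for a time $\ell_t$.

Let $2a>0$ be the minimum mean-square error for one sign observed for time $16$. Conditioning on $S$ can only reduce the error, so
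$$\mathsf E|h(X_t)-\pi_t(h)|^2\ge am .$$

**Step 3:** Error with $X_0$. Let $T$ be an integer, and set $\hat S:=(S_{k/m})_{k\le mT}$. An increment of $\hat S$ is determined by a Poisson number of jumps, with mean $1/m$, and by their directions. Comparing the Poisson law with the geometric law of the same mean, the entropy of one increment is at most $(2+\log4m)/m$.

Next, apply (12) conditionally on $(\omega,\hat S)$, with the estimator $h(X_{\lfloor mt\rfloor/m})$. Its mean-square error is at most $4m\cdot m^{-1}=4$. Hence $I(S;Z_{[0,T]}\mid\omega,\hat S)\le2T$. By (12) and the chain rule,
$$\tfrac12\int_0^T\mathsf E|h(X_t)-\pi_t^{X_0}(h)|^2dt=I(S;Z_{[0,T]}\mid\omega)\le T(4+\log4m).$$

**Step 4:** Choose $m$ so large that $8+2\log4m\le am/2$, and let $f$ be the first coordinate of $h$. By Steps 2 and 3, orthogonality, and the symmetry between coordinates,
$$\frac1T\int_0^T\mathsf E|\pi^{X_0}_t(f)-\pi_t(f)|^2dt\ge\frac a2\quad\text{for every integer }T\ge1 .$$
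By reversibility, the integrand equals $\|R_tf\|_2^2$, which is non-increasing by Prop. 2. It is therefore at least $a/2$ for all $t$. Since $|R_tf|\le2$, it follows that $\|R_tf\|_1\ge a/4$. Prop. 2, with $\nu=(1+f)\mu$, gives the claim. ∎
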